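\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Corr}{\mathcal{C}}
\newcommand{\Pois}{\mathcal{P}}
\newcommand{\Sing}{\mathfrak{S}}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\begin{document}

\title{Integer points on spheres at the scale of the mean spacing.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integer points on the sphere of radius $\sqrt n$ in $\R^d$ are a basic example of a family of closed orbits of a semisimple group. We determine, up to an absolute constant, how many of their correlations at the mean spacing are those of a Poisson process. As $n\to\infty$ through all integers, the $k$-point correlation is Poissonian, with a polynomial rate, for $k\le d-20$. It diverges for $k\ge d+3$. It follows that the nearest neighbour distribution is asymptotically within $2e^{-(d-21)/4}$ of the exponential law.
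\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{General introduction.}
Einsiedler, Margulis and Venkatesh \cite{EMV} showed that a large closed orbit of a semisimple group is equidistributed, inside a suitable larger closed orbit, with a polynomial rate. They applied this to problems of Linnik type, which concern the integer points on the level sets of an invariant polynomial. Their theorem sees these points down to a scale that is a small negative power of their number.

Equidistribution cannot hold below the mean spacing of the points. At the mean spacing itself there is a finer question: do the points look like independent random points? We study this question for the oldest Linnik problem, that of
\[
\E_n=\{x\in\Z^d:|x|^2=n\}.
\]
The stabilizer of a point is a form of $\mathrm{SO}_{d-1}$, and $\E_n$ corresponds to closed orbits of such groups in an adelic quotient of $\mathrm{SO}_d$, as in \cite{EV}.

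\subsection{Correlations.}
Let $\omega_s$ be the area of the unit sphere in $\R^s$. Put $P=\sqrt n$ and $N=|\E_n|$. The \emph{mean spacing} $R$ is defined by
\[
NR^{d-1}=\omega_dP^{d-1}.
\]
For $k\ge2$ write $r=k-1$. For a compactly supported function $F$ on $(\R^d)^r$ put
\[
\Corr_k(F,n)=\frac1N\sum_{\substack{x_0,\dots,x_r\in\E_n\\ \text{distinct}}}
F\Bigl(\frac{x_1-x_0}{R},\dots,\frac{x_r-x_0}{R}\Bigr).
\]
If the $N$ points were independent and uniform on the sphere, the expectation of this quantity would tend to
\[
\Pois_k(F)=\frac1{\omega_d}\int_{S^{d-1}}\int_{(\theta^\perp)^r}F(U)\,dU\,d\theta .
\]
This is the $k$-point correlation of a Poisson process of intensity one in a random tangent plane.

\begin{thm}\label{main}
Let $2\le k\le d-20$. There exists $\delta>0$, depending only on $d$, so that for every compactly supported Lipschitz function $F$ and every $n\ge1$,
\[
\Corr_k(F,n)=\Pois_k(F)+O_{d,F}(n^{-\delta}).
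\]
\end{thm}

The range of $k$ is the correct one, apart from the value of the constant.

\begin{thm}\label{fail}
Let $d\ge8$, and let $F\ge0$ be continuous and compactly supported, with $F(0)>0$.
\begin{enumerate}
\item If $k\ge d+3$, then $\Corr_k(F,n)\to\infty$ as $n\to\infty$.
\item If $k\ge d+1$, then $\Corr_k(F,n)$ is unbounded in $n$.
\end{enumerate}
\end{thm}

For $x\in\E_n$, let $\vartheta(x)$ be the volume of a $(d-1)$-dimensional ball of radius $R^{-1}\mathrm{dist}(x,\E_n\setminus\{x\})$. For random points, $\vartheta$ has the exponential law in the limit.

\begin{cor}\label{nn}
For $d\ge22$,
\[
\limsup_{n\to\infty}\ \sup_{t\ge0}\Bigl|\frac1N\#\{x\in\E_n:\vartheta(x)>t\}-e^{-t}\Bigr|\le 2e^{-(d-21)/4}.
\]
\end{cor}

Some comments are in order.
\begin{itemize}
\item There is no average over $n$ and no arithmetic condition on $n$. The singular series of $n$ cancels exactly against the normalization of $R$.
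\item The results fall short of what one would most like to know. We do not prove that the limiting process is exactly Poisson in any fixed dimension. We also treat a single family of closed orbits, whereas \cite{EMV} is a general theorem.
\item Theorem \ref{fail} shows that convergence of all the correlations, the usual route to an exact Poisson law, is false here. It does not contradict such a law, because the divergence we exhibit comes from a vanishing proportion of the points.
\end{itemize}

\subsection{Outline of the proof.}
Write $x=x_0$ and $y_i=x_i-x_0$. The $k$ quadratic equations become
\begin{equation}\label{system}
|x|^2=n,\qquad 2x\cdot y_i+|y_i|^2=0\quad(1\le i\le r).
\end{equation}
We fix the short vectors $y_i$ and count the long vector $x$. There are three steps.
\begin{enumerate}
\item All but one of the equations are linear in $x$. They confine $x$ to a coset of a lattice $M$ of rank at least $21$. At the mean spacing the covolume of $M$ is $O(P)$, however large $d$ is. This is small enough for the circle method to handle the remaining equation.
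\item The resulting singular series may be large, and must be controlled on average. The relevant moduli can far exceed $R$, so the $y_i$ are not equidistributed to those moduli. We average instead over reduced bases of $M$, whose vectors are typically much longer than the $y_i$.
\item Linearly dependent tuples $(y_i)$ would contribute as much as the main term if the linear equations were always soluble. They are negligible because the points must lie on a sphere. The independent tuples give $\Pois_k(F)$.
\end{enumerate}

\subsection{Organization of the paper.}
Notation is set up in \S\ref{notation}. The three steps are carried out in \S\ref{circle}, \S\ref{lattices} and \S\ref{proof}. Theorem \ref{fail} is proved in \S\ref{divergence}, and Corollary \ref{nn} in \S\ref{application}.

\subsection{Connection to existing work.}
\subsubsection{Local statistics on spheres.}
Bourgain, Rudnick and Sarnak \cite{BRS1,BRS2} began the study of these statistics. For $d=3$ they conjecture the exponential nearest neighbour law. For $d\ge4$ they observe that the minimal spacing and the covering radius differ from those of random points. Those two quantities live far below and far above the mean spacing. Theorem \ref{main} shows that in large dimension the behaviour at the mean spacing is nevertheless random to high order. The example in \S\ref{divergence} uses the structure near a coordinate axis that also produces the large holes of \cite{BRS1}. For $d=2$, Kurlberg and Lester \cite{KL} obtain Poisson statistics for most $n$.

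\subsubsection{Poisson statistics to finite order.}
Correlations up to an order that grows with a parameter are known for almost every flat torus \cite{V} and for almost every sequence $\alpha n^d$ modulo one \cite{LRT}. The passage to an approximate gap distribution, as in Corollary \ref{nn}, is standard and appears in \cite{LRT}. Those results concern almost every member of a continuous family, while $\E_n$ is a deterministic set.

\subsubsection{Methods.}
Counting $k$-tuples with a given Gram matrix is the problem of representing a $k$-ary form by a $d$-ary form. The classical local-global theorem \cite{HKK} needs $d\ge2k+3$. The ergodic method of \cite{EV} works in bounded codimension, under restrictions on the represented form. Here all Gram matrices, including degenerate ones, must be summed, and we use neither approach.

Our tools are classical. Section \ref{circle} is Hardy's circle method for theta series, made uniform in the lattice. Sorting tuples by the lattice they span goes back to Rogers \cite{Ro}, and counting lattices by reduced bases to Schmidt \cite{Sch}.

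\subsection{Remarks on generalizations.}
We have not optimized the constant $20$. The argument depends on the linearity in $x$ of all but one of the equations \eqref{system}. It therefore says nothing about the invariants of higher degree treated in \cite{EMV}.

\section{Notation and first facts.}\label{notation}

\subsection{Constants.}
Implied constants may depend on $d$ and $F$, and $n$ is assumed large. We write $e(t)=e^{2\pi it}$ and $t_+=\max(t,0)$. The divisor function is $\tau(q)$.

\subsection{Lattices.}
Let $M$ be a lattice of rank $s$ in a Euclidean space, with covolume $\Delta=\Delta(M)$ and successive minima $\lambda_1\le\dots\le\lambda_s$. We use the following standard facts \cite{Ca}. One has $\lambda_1\cdots\lambda_s\asymp\Delta$, and $M$ has a basis with $|v_i|\asymp\lambda_i$. The minima of the dual lattice $M^*$ are $\asymp\lambda_i^{-1}$, and its nonzero vectors have length at least $\lambda_s^{-1}$. Any coset of $M$ has
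\begin{equation}\label{count}
\ll\prod_{i=1}^s(1+T/\lambda_i)
\end{equation}
points in a ball of radius $T$.

A lattice $M\subset\Z^d$ is \emph{primitive} if $M=\Z^d\cap\R M$. In that case $\Z^d\cap M^\perp$ has the same covolume as $M$, and the restriction map $\Z^d\to M^*$ is onto \cite{Sch}. Since $\lambda_1\ge1$, we also have $\lambda_s\ll\Delta$.

\begin{lem}\label{linear}
Let $f:\Z^j\to\Z/q$ be a homomorphism whose image has order $q'$, where $j\le d$. Let $w$ be uniformly distributed on a product of intervals, each containing at least $T\ge1$ integers. Then $f(w)=0$ with probability $\ll1/q'+1/T$.
\end{lem}

\begin{proof}
The kernel of $f$ has covolume $q'$ and all its minima are at least $1$. By \eqref{count} it has $\ll T^j/q'+T^{j-1}$ points in a cube of side $T$. Cover the box by such cubes.
\end{proof}

\subsection{Gauss sums.}
For $M\subset\Z^d$ of rank $s$ put
\[
\kappa_q(M)=\#\{h\in M/qM:\ 2h\cdot v\equiv0 \pmod q\text{ for all }v\in M\}.
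\]
This is the order of the kernel, modulo $q$, of an integer matrix of determinant $2^s\Delta^2$. Hence
\begin{equation}\label{kappa}
\kappa_q(M)\le2^s\Delta^2 .
\end{equation}
For $b\in\Z^d$, $w\in M^*$ and $(a,q)=1$ define
\[
G(a,q;w)=q^{-s}\sum_{v\in M/qM}e\Bigl(\frac{a|b+v|^2+w\cdot(b+v)}q\Bigr).
\]
Expanding $|G|^2$, and summing first over pairs with a fixed difference, gives
\begin{equation}\label{gauss}
|G(a,q;w)|\le q^{-s/2}\kappa_q(M)^{1/2}\ll q^{-s/2}\Delta .
\end{equation}
Finally set
\[
A_q=A_q(b+M)=\sum_{a\in(\Z/q)^\times}G(a,q;0)\,e(-an/q).
\]
Then
\begin{equation}\label{Aq}
|A_q|\le\min\bigl(q,\ q^{1-s/2}\kappa_q(M)^{1/2}\bigr).
\end{equation}

\section{One quadratic equation on a lattice coset.}\label{circle}

\begin{prop}\label{coset}
Let $M\subset\Z^d$ have rank $s\ge21$, with $\Delta\ll P$ and $\lambda_s\le P^{1/2}$. Let $b\in\Z^d$, and let $\xi$ be the component of $b$ orthogonal to $M$. Then
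\[
\#\{x\in b+M:|x|^2=n\}
=\frac{\omega_s}{2\Delta}\,(n-|\xi|^2)_+^{s/2-1}\sum_{q\ge1}A_q
+O\Bigl(\frac{P^{s-3}}\Delta\Bigr).
\]
\end{prop}

\begin{proof}
Put $\Theta(\alpha)=\sum_{x\in b+M}e^{-\pi|x|^2/n}e(\alpha|x|^2)$. The number we want is
\[
e^\pi\int_0^1\Theta(\alpha)e(-n\alpha)\,d\alpha .
\]
Use the Farey dissection of order $\lfloor P\rfloor$. The arc around $a/q$ consists of points $a/q+\beta$. It contains those with $|\beta|\le1/(2qP)$ and is contained in those with $|\beta|\le1/(qP)$. Write $z=1/n-2i\beta$. Poisson summation on each coset of $qM$ gives
\begin{equation}\label{theta}
\Theta(a/q+\beta)=\frac{e^{-\pi z|\xi|^2}}{\Delta z^{s/2}}\sum_{w\in M^*}G(a,q;w)\,e^{-\pi|w|^2/(q^2z)} .
\end{equation}

\emph{The terms $w\ne0$.} Let $H=\mathrm{Re}\,(q^2z)^{-1}=(nq^2|z|^2)^{-1}$. On the arc, $nq^2|z|^2=q^2/n+4nq^2\beta^2\le5$, so $H\ge1/5$. Also $(q|z|)^{-s/2}=P^{s/2}H^{s/4}$. For $w\ne0$,
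\[
H^{s/4}e^{-\pi H|w|^2/2}\ll|w|^{-s/2}\le\lambda_s^{s/2}\le P^{s/4}.
\]
By \eqref{count} applied to $M^*$, we have $\sum_we^{-\pi|w|^2/10}\ll\Delta$. Together with \eqref{gauss}, this shows that the terms $w\ne0$ in \eqref{theta} total
\[
\ll P^{3s/4}\Delta\ll P^{3s/4+2}/\Delta\le P^{s-3}/\Delta .
\]
The arcs have total length $1$, so this is acceptable.

\emph{The term $w=0$.} Extend each integral over $\beta$ to the whole line. By \eqref{gauss} the total error is
\[
\ll\sum_{q\le P}q\cdot q^{-s/2}(qP)^{s/2-1}\ll P^{s/2}.
\]
Since $e^\pi e(-n\beta)=e^{\pi nz}$, the completed integral is
\[
\int_\R z^{-s/2}e^{\pi z(n-|\xi|^2)}\,d\beta
=\frac{\pi^{s/2}}{\Gamma(s/2)}(n-|\xi|^2)_+^{s/2-1}
=\frac{\omega_s}2(n-|\xi|^2)_+^{s/2-1}.
\]
Extending the sum to $q>P$ costs $\ll P^{s-2}\sum_{q>P}q^{1-s/2}\ll P^{s/2}$. Finally, $P^{s/2}\ll P^{s-3}/\Delta$.
\end{proof}

\subsection{The number of points.}
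For $\gamma\in\Q/\Z$, let $g(\gamma)$ be the mean value of $e(\gamma(|x|^2-n))$ over $x\in\Z^d$. If $\gamma$ has order $q$, then $|g(\gamma)|\le(2/q)^{d/2}$. The singular series $\Sing(n)=\sum_\gamma g(\gamma)$ satisfies $\Sing(n)\asymp1$, and $N\asymp P^{d-2}$. Both facts are classical for all $d\ge5$ \cite[Chapter 11]{Iw}. For $d\ge21$, Proposition \ref{coset} with $M=\Z^d$ gives
\begin{equation}\label{NR}
N=\frac{\omega_d}2\Sing(n)P^{d-2}\bigl(1+O(P^{-1})\bigr),\qquad
R^{d-1}=\frac{2P}{\Sing(n)}\bigl(1+O(P^{-1})\bigr).
\end{equation}

\section{Averages over primitive lattices.}\label{lattices}

In this section $21\le s\le d$, and $M$ runs over the primitive sublattices of $\Z^d$ of rank $s$.

\begin{prop}\label{average}
For $X\ge1$ and $q\ge1$:
\begin{enumerate}
\item $\#\{M:\Delta(M)\le X\}\ll X^d$;
\item if $X\ll P$, then $\#\{M:\Delta(M)\le X,\ \lambda_s>P^{1/2}\}\ll X^dP^{-3}$;
\item $\sum_{\Delta(M)\le X}\kappa_q(M)\ll X^dq^{s-5}\tau(q)^2$.
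\end{enumerate}
\end{prop}

\begin{proof}
Let $T=(T_1\le\dots\le T_s)$ be powers of $2$, with $T_1\ge1$. Say that $M$ has \emph{type} $T$ if $T_i\le\lambda_i<2T_i$ for all $i$. Put $X_T=T_1\cdots T_s$ and $K_T=T_s/T_1$. The types with $\Delta(M)\le X$ have $X_T\ll X$. There are at most $(1+a)^s$ types with a given value of $X_T$ and with $K_T=2^a$.

Take a basis of $M$ with $|v_i|\ll T_i$. Replacing $v_i$ by $v_i+\sum_{j<i}c_{ij}v_j$, with integers $0\le c_{ij}\le T_i/T_j$, produces at least
\[
\prod_{j<i}T_i/T_j\ge K_T^{s-1}\ge K_T^{20}
\]
different bases. All of them lie in the box
\[
\mathcal B_T=\prod_{i=1}^s\bigl(\Z^d\cap[-CT_i,CT_i]^d\bigr),
\]
for a suitable constant $C\ge1$. This box has $\asymp X_T^d$ elements. So there are $\ll X_T^dK_T^{-20}$ lattices of type $T$. Summing over $T$ gives (1).

In (2) we have $T_1\ll P^{1/21}$ and $T_s\gg P^{1/2}$. Thus $K_T\gg P^{2/5}$, and the same sum gives the claim.

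For (3) it suffices to prove that
\begin{equation}\label{type}
\sum_{M\text{ of type }T}\kappa_q(M)\ll X_T^dK_T^{-5}q^{s-5}\tau(q)^2 .
\end{equation}
If $q\ge X_T^{3/s}$, then \eqref{kappa} gives $\kappa_q(M)\ll q^{2s/3}\le q^{s-5}$, and \eqref{type} follows. We may therefore assume that $q<X_T^{3/s}\le T_s^3$.

For $v=(v_1,\dots,v_s)\in\mathcal B_T$, let $Z(v)$ be the number of $h\in(\Z/q)^5$ such that the vector $u=2\sum_{j\le5}h_jv_j\in(\Z/q)^d$ satisfies
\begin{equation}\label{rows}
u\cdot v_i=0\qquad(6\le i\le20).
\end{equation}
Suppose $v$ is a basis of $M$, and project the group counted by $\kappa_q(M)$ to its last $s-5$ coordinates. The kernel of this projection has at most $Z(v)$ elements. Hence $\kappa_q(M)\le q^{s-5}Z(v)$.

Now choose $v$ uniformly in $\mathcal B_T$. Fix $h$, and let $q_1$ be the order of $2h$. The order $q_2$ of $u$ divides $q_1$. Each coordinate of $q_2u$ is a linear form of order $q_1/q_2$ in five entries of $v$, and different coordinates involve different entries. Apply Lemma \ref{linear} to fifteen of these coordinates. It shows that $u$ has order $q_2$ with probability $\ll(q_2/q_1+1/T_1)^{15}$.

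Given $u$ of order $q_2$, the fifteen conditions \eqref{rows} are independent. By the same lemma, each has probability $\ll1/q_2+1/T_1$. Since
\[
(q_2/q_1+1/T_1)(1/q_2+1/T_1)\le1/q_1+3/T_1,
\]
the probability of \eqref{rows} is $\ll\tau(q)(1/q_1+1/T_1)^{15}$.

At most $(2q_1)^5$ vectors $h$ give a particular value of $q_1$. So the mean of $Z(v)$ is
\[
\ll\tau(q)^2\bigl(1+q^5T_1^{-15}\bigr)\ll\tau(q)^2K_T^{15}.
\]
Each lattice of type $T$ has at least $K_T^{20}$ bases in $\mathcal B_T$, and \eqref{type} follows.
\end{proof}

\section{Proof of Theorem \ref{main}.}\label{proof}

\subsection{Setup.}
Let $\mathcal Y$ be the set of tuples $Y=(y_1,\dots,y_r)$ of distinct nonzero vectors in $\Z^d$ with $Y/R$ in the support of $F$. Let $\nu(Y)$ be the number of integer solutions $x$ of \eqref{system}. Then
\[
N\,\Corr_k(F,n)=\sum_{Y\in\mathcal Y}F(Y/R)\,\nu(Y).
\]
For $Y\in\mathcal Y$, let $\rho$ be the dimension of its span, and put
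\[
\Lambda_Y=\Z^d\cap\mathrm{span}(Y),\qquad M_Y=\Z^d\cap\mathrm{span}(Y)^\perp .
\]
The lattice $M_Y$ has rank $s=d-\rho\ge21$. The two lattices have the same covolume $\Delta$, and $\Delta\ll R^\rho\ll P$ by \eqref{NR}.

Call $Y$ \emph{soluble} if the linear equations in \eqref{system} have an integer solution $b$. Their solutions then form the coset $b+M_Y$. If $Y$ is not soluble, then $\nu(Y)=0$.

We use two parameters,
\[
Q=R^\eta,\qquad\epsilon=Q^{-(r+3)},
\]
where $\eta>0$ is small in terms of $d$. Exponents written $O(1)$ depend only on $d$.

The next lemma converts averages over lattices into averages over $Y$.

\begin{lem}\label{transfer}
Fix $1\le\rho\le r$, and let $X_0\ll R^\rho$. Let $\phi\ge0$ be a function on primitive lattices of rank $s=d-\rho$. Suppose that $\sum_{\Delta(M)\le X}\phi(M)\le\Phi X^d$ for all $1\le X\le X_0$. Then
\[
\sum_{\substack{Y\in\mathcal Y\text{ of rank }\rho\\ \Delta\le X_0}}\phi(M_Y)\frac{P^{s-2}}\Delta\ll\Phi N\,\frac{X_0}{R^\rho}.
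\]
\end{lem}

\begin{proof}
The minima of $\Lambda_Y$ are $\ll R$. So by \eqref{count} a given $M$ arises from $\ll(R^\rho/\Delta)^r$ tuples. Summing over dyadic ranges of $\Delta$ gives the bound
\[
\Phi P^{s-2}R^{\rho r}X_0^{d-r-1}
=\Phi P^{s-2}R^{\rho(d-1)}(X_0/R^\rho)^{d-r-1}.
\]
Here $d-r-1\ge1$, and $P^{s-2}R^{\rho(d-1)}\asymp P^{d-2}\asymp N$.
\end{proof}

\subsection{Truncating the singular series.}
For soluble $Y$, with $\xi$ as in Proposition \ref{coset}, put
\[
\nu_Q(Y)=\frac{\omega_s}{2\Delta}(n-|\xi|^2)_+^{s/2-1}\sum_{q\le Q}A_q(b+M_Y).
\]
For other $Y$ put $\nu_Q(Y)=0$. By \eqref{Aq},
\begin{equation}\label{trivial}
|\nu_Q(Y)|\ll Q^2P^{s-2}/\Delta .
\end{equation}
We claim that
\begin{equation}\label{truncate}
\sum_{Y\in\mathcal Y}|\nu(Y)-\nu_Q(Y)|\ll NQ^{-1/3}.
\end{equation}

First consider those $Y$ with $\lambda_s(M_Y)>P^{1/2}$. All the minima of $M_Y$ are $\ll P$, so \eqref{count} gives $\nu(Y)\ll P^s/\Delta$. The same bound holds for $\nu_Q(Y)$. By Proposition \ref{average}(2) and Lemma \ref{transfer}, these $Y$ contribute $\ll N/P$.

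For the other $Y$, Proposition \ref{coset} and \eqref{Aq} give
\[
|\nu(Y)-\nu_Q(Y)|\ll\frac{P^{s-2}}\Delta\Bigl(P^{-1}+\sum_{q>Q}q^{1-s/2}\kappa_q(M_Y)^{1/2}\Bigr).
\]
By Cauchy--Schwarz and Proposition \ref{average}(1),(3),
\[
\sum_{\Delta(M)\le X}q^{1-s/2}\kappa_q(M)^{1/2}\ll X^d\tau(q)q^{-3/2}.
\]
So Lemma \ref{transfer} applies with $\Phi\ll Q^{-1/3}$. This proves \eqref{truncate}.

Call $Y$ \emph{thin} if $\Delta<\epsilon R^\rho$. Lemma \ref{transfer} with $\phi=1$ gives
\begin{equation}\label{thin}
\sum_{Y\in\mathcal Y\text{ thin}}P^{s-2}/\Delta\ll\epsilon N .
\end{equation}
By \eqref{trivial}, the thin tuples contribute $\ll NQ^2\epsilon$ to $\sum|\nu_Q(Y)|$.

\subsection{Dependent tuples.}
Suppose that $Y$ is soluble, not thin, and of rank $\rho<r$. After reordering, $y_1,\dots,y_\rho$ are independent.

In a basis of $\Lambda_Y$, the determinant of any $\rho$ of the $y_i$ is an integer of size $\ll R^\rho/\Delta\le1/\epsilon$. By Cramer's rule there are $\ll\epsilon^{-O(1)}$ possibilities for the coefficients that express $y_{\rho+1},\dots,y_r$ in terms of $y_1,\dots,y_\rho$. Fix these coefficients, and write $y_{\rho+1}=\sum_{i\le\rho}c_iy_i$. Solubility forces
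\[
\Bigl|\sum_{i\le\rho}c_iy_i\Bigr|^2=-2b\cdot y_{\rho+1}=\sum_{i\le\rho}c_i|y_i|^2 .
\]
This is an identity in $y_1,\dots,y_\rho$ only if $c_i^2=c_i$ for all $i$ and $c_ic_j=0$ for $i\ne j$. That would make $y_{\rho+1}$ equal to zero or to an earlier $y_i$, which is excluded.

Hence there are $\ll R^{d\rho-1}$ choices for $y_1,\dots,y_\rho$. By \eqref{trivial}, the dependent tuples that are not thin contribute
\begin{equation}\label{dependent}
\ll\epsilon^{-O(1)}R^{d\rho-1}P^{s-2}R^{-\rho}\ll N\epsilon^{-O(1)}R^{-1}
\end{equation}
to $\sum|\nu_Q(Y)|$.

\subsection{Independent tuples: the local factor.}
From now on $s=d-r$. Put $V(Y)=|y_1\wedge\dots\wedge y_r|$. If $Y$ has rank $r$, then $V(Y)=m\Delta$, where $m$ is the index in $\Lambda_Y$ of the lattice generated by $Y$.

For $\gamma\in\Q/\Z$, $\alpha\in(\Q/\Z)^r$ and any $Y\in(\Z^d)^r$, let $B(\gamma,\alpha;Y)$ be the mean value over $x\in\Z^d$ of the periodic function
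\[
e\Bigl(\gamma(|x|^2-n)+\sum_{i=1}^r\alpha_i(2x\cdot y_i+|y_i|^2)\Bigr).
\]
Let $D=C_1Q/\epsilon$, where $C_1\ge1$ is a large constant. Define
\[
\sigma(Y)=\sum_{\mathrm{ord}(\gamma)\le Q}\ \sum_{\mathrm{ord}(\alpha)\le D}B(\gamma,\alpha;Y).
\]
This sum has $\ll\epsilon^{-O(1)}$ terms. Each has modulus at most $1$ and is periodic in $Y$ with period at most $QD$.

\begin{lem}\label{local}
Let $Y\in\mathcal Y$ have rank $r$. Then $|\sigma(Y)|\ll Q^{r+2}m$. If $Y$ is not thin, then
\[
\sigma(Y)=2^rm\sum_{q\le Q}A_q(b+M_Y)
\]
when $Y$ is soluble, and $\sigma(Y)=0$ otherwise.
\end{lem}

\begin{proof}
Define $\ell:\Z^d\to\Z^r$ by $\ell(x)=(2x\cdot y_i)_i$. Let $I$ be its image, and let $c=(|y_i|^2)_i$. Since $\Z^d\to\Lambda_Y^*$ is onto, $I$ has index $2^rm$ in $\Z^r$ and contains $2m\Z^r$.

Fix $\gamma$ of order $q$. Translating $x$ by $q\Z^d$ shows that $B(\gamma,\alpha;Y)=0$ unless $\alpha$ annihilates $qI$. The annihilator is a group of order $q^r2^rm$. This gives the first claim.

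If $Y$ is not thin, then $m\ll1/\epsilon$. So every element of the annihilator has order at most $2mq\le D$. Summing over the annihilator replaces the factor involving $\alpha$ by $q^r2^rm$ times the indicator of the condition
\[
\ell(x)+c\in qI .
\]
This condition is never satisfied if $Y$ is not soluble. If $Y$ is soluble, it says that $x\in b+M_Y+q\Z^d$, and this set has density $q^{-r}$. Thus
\[
\sum_\alpha B(\gamma,\alpha;Y)=2^rm\,q^{-s}\sum_{v\in M_Y/qM_Y}e\bigl(\gamma(|b+v|^2-n)\bigr).
\]
Now sum over $\gamma$.
\end{proof}

Next we compute the mean value $\bar\sigma$ of $\sigma$ over $(\Z^d)^r$. The substitution $x_i=x+y_i$ shows that the mean of $B(\gamma,\alpha;\cdot)$ is
\[
g\Bigl(\gamma-\sum_i\alpha_i\Bigr)\,g(\alpha_1)\cdots g(\alpha_r).
\]
Every $k$-tuple of elements of $\Q/\Z$, all of order at most $Q^{1/k}$, occurs as the list of arguments here, and no tuple occurs twice. The bound on $g$ therefore gives
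\begin{equation}\label{mean}
\bar\sigma=\Sing(n)^k+O(Q^{-1/k}).
\end{equation}

\subsection{Independent tuples: the main term.}
Let $Y$ be soluble, of rank $r$, and not thin. The vector $\xi$ lies in the span of $Y$ and satisfies $\xi\cdot y_i=-|y_i|^2/2$. The basis dual to $Y$ has lengths $\ll R^{r-1}/V(Y)\le1/(\epsilon R)$. Hence $|\xi|\ll R/\epsilon$, and
\[
(n-|\xi|^2)^{s/2-1}=P^{s-2}\bigl(1+O(\epsilon^{-2}R^{-1})\bigr).
\]
Put
\[
F_\epsilon(U)=\frac{F(U)}{\max(V(U),\epsilon)} .
\]
This function has Lipschitz norm $\ll\epsilon^{-2}$. By Lemma \ref{local}, every $Y\in\mathcal Y$ of rank $r$ that is not thin satisfies
\begin{equation}\label{pointwise}
F(Y/R)\,\nu_Q(Y)=\frac{\omega_sP^{s-2}}{2^{r+1}R^r}F_\epsilon(Y/R)\,\sigma(Y)
+O\Bigl(\frac{Q^2}{\epsilon^2R}\cdot\frac{P^{s-2}}\Delta\Bigr).
\end{equation}
By Lemma \ref{transfer}, the error terms in \eqref{pointwise} total $\ll N\epsilon^{-O(1)}R^{-1}$.

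We now extend the sum of the main terms in \eqref{pointwise} to all $Y\in(\Z^d)^r$. Two kinds of tuples are added.
\begin{itemize}
\item For a thin tuple of rank $r$, Lemma \ref{local} bounds the main term by $O(Q^{r+2}P^{s-2}/\Delta)$. By \eqref{thin} these tuples add $\ll NQ^{r+2}\epsilon=N/Q$.
\item There are $\ll R^{dr-1}$ tuples of rank less than $r$ in the support. They add $\ll N\epsilon^{-O(1)}R^{-1}$.
\end{itemize}
Splitting into residue classes, separately for each term of $\sigma$, gives
\[
\sum_{Y\in(\Z^d)^r}F_\epsilon(Y/R)\,\sigma(Y)
=R^{dr}\Bigl(\bar\sigma\int F_\epsilon+O(\epsilon^{-O(1)}R^{-1})\Bigr).
\]

The function $V(U)$ is the product of the distances from each $u_i$ to the span of its predecessors. These spans have codimension at least $3$, so $V^{-2}$ is locally integrable. Since $|F_\epsilon-F/V|\le\epsilon|F|V^{-2}$, we get
\[
\int F_\epsilon=\int F/V+O(\epsilon).
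\]
For $U$ of rank $r$, the set of $\theta\in S^{d-1}$ orthogonal to $U$ is a unit sphere of area $\omega_s$. Integrating over the pairs $(\theta,U)$ with $\theta\perp U$ in the two possible orders, by the coarea formula, gives
\[
\Pois_k(F)=\frac{\omega_s}{\omega_d}\int_{(\R^d)^r}\frac{F(U)}{V(U)}\,dU .
\]
Finally, \eqref{NR} shows that
\[
\frac1N\cdot\frac{\omega_sP^{s-2}}{2^{r+1}}R^{(d-1)r}\,\Sing(n)^{r+1}
=\frac{\omega_s}{\omega_d}\bigl(1+O(P^{-1})\bigr).
\]

Combining these facts with \eqref{truncate}, \eqref{thin}, \eqref{dependent} and \eqref{mean}, we obtain
\[
\Corr_k(F,n)=\Pois_k(F)+O\bigl(Q^{-1/3}+Q^{-1/k}+\epsilon^{-O(1)}R^{-1}\bigr).
\]
If $\eta$ is small enough, the error is a negative power of $R$, and hence of $n$. This proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{fail}.}\label{divergence}

There is $c>0$ so that $F(U)\ge c$ whenever all $|u_i|\le c$.

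Suppose that $n=a^2+l$ with $a\in\Z$ and $R^2\ll l\ll P$. The points of $\E_n$ with last coordinate $a$ correspond to the representations of $l$ as a sum of $d-1$ squares. There are $\asymp l^{(d-3)/2}$ of them. They lie on a sphere of dimension $d-2$ and radius $\sqrt l$.

Partition that sphere into $\ll(\sqrt l/R)^{d-2}$ cells of diameter at most $cR$. At least half of the points lie in cells that contain $\gg R^{d-2}l^{-1/2}$ points. This last quantity is $\gg R^{(d-3)/2}$, so it tends to infinity. Counting $k$-tuples of distinct points inside single cells, and using $N\asymp R^{(d-1)(d-2)}$, we find that
\begin{equation}\label{cluster}
\Corr_k(F,n)\gg l^{(d-3)/2}\bigl(R^{d-2}l^{-1/2}\bigr)^{k-1}R^{-(d-1)(d-2)} .
\end{equation}

For (1), take $a=\lfloor P\rfloor-1$. Then $l\asymp P\asymp R^{d-1}$, and the right side of \eqref{cluster} is
\[
\asymp R^{\frac12\left((k-1)(d-3)-(d-1)^2\right)}.
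\]
For $k\ge d+3$ the exponent is at least $(d-7)/2>0$.

For (2), take $n=a^2+\lfloor a^{2/(d-1)}\rfloor$ with $a\to\infty$. Then $l\asymp R^2$, and the right side of \eqref{cluster} is
\[
\asymp R^{k(d-3)-(d-1)(d-2)}.
\]
For $k\ge d+1$ the exponent is at least $d-5>0$. \qed

\section{An application: nearest neighbours.}\label{application}

We prove Corollary \ref{nn}. Put $K=d-21\ge1$ and fix $t>0$. Let $\varrho$ be the radius of a $(d-1)$-dimensional ball of volume $t$. For $x\in\E_n$, let $Z(x)$ be the number of other points of $\E_n$ within distance $\varrho R$ of $x$. Then $\vartheta(x)>t$ exactly when $Z(x)=0$.

Approximate the indicator of $\{|u_1|,\dots,|u_j|\le\varrho\}$ from above and below by Lipschitz functions. Theorem \ref{main} then gives
\[
\frac1N\sum_{x\in\E_n}\binom{Z(x)}j\longrightarrow\frac{t^j}{j!}\qquad(1\le j\le K).
\]
Let $f_n(t)$ be the proportion of $x\in\E_n$ with $\vartheta(x)>t$. By the Bonferroni inequalities, every limit point of $f_n(t)$ lies between
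\[
\sum_{j<K}\frac{(-t)^j}{j!}\quad\text{and}\quad\sum_{j\le K}\frac{(-t)^j}{j!}.
\]
The same is true of $e^{-t}$. Hence
\[
\limsup_{n\to\infty}|f_n(t)-e^{-t}|\le t^K/K! .
\]
For $t\le K/4$ the right side is at most $(e/4)^K\le e^{-K/4}$. The bound is uniform in this range, because $f_n$ is decreasing and $e^{-t}$ is continuous. For $t>K/4$, both $f_n(t)$ and $e^{-t}$ lie between $0$ and $2e^{-K/4}+o(1)$, again by monotonicity. The corollary follows. \qed

\end{document}
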